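\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\HH{{\mathcal H}}
\def\U{{\mathcal U}}
\def\g{\gamma}
\def\f{\varphi}
\def\<{\langle}
\def\>{\rangle}
\def\Exp{{\rm Exp}}
\def\fin{{\rm fin}}
\def\diff{{\rm Diff}_+(S^1)}
\def\tdiff{\widetilde{{\rm Diff}_+(S^1)}}
\def\WP{{\rm WP}(S^1)}
\def\tWP{\widetilde{{\rm WP}(S^1)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Positive energy representations of the Weil--Petersson group of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

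\begin{document}
\maketitle

\begin{abstract}
We prove that every positive energy projective unitary representation of $\diff$ has a continuous extension to the Weil--Petersson group $\WP$, which consists of the absolutely continuous homeomorphisms $\g$ with $\log\g'\in H^{1/2}$. This is optimal: in every non-trivial representation, the strong closure of $\diff$ is isomorphic to $\WP$ as a topological group. In particular, the known extension to the Sobolev groups $\D^s(S^1)$, $s>3$, holds for all $s>\frac32$, and $\frac32$ is the exact threshold. The multiplier representations of the universal cover with the Bott cocycle extend as well, whether or not they are direct sums of irreducibles.

We also prove that the stress-energy tensor is essentially self-adjoint on all real vector fields of class $H^{3/2}$, and that conformal nets and their locally normal representations are Weil--Petersson covariant.
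\end{abstract}

\section{Introduction}
The group $\diff$ of orientation preserving smooth diffeomorphisms of the circle is the symmetry group of chiral conformal field theory, where it acts through projective unitary representations of positive energy. The irreducible ones are obtained by integrating the unitary lowest weight modules of the Virasoro algebra \cite{GW85,TL99}, and are labelled by a central charge $c$ and a lowest weight $h$. It is natural to ask how much regularity these representations actually require.

Carpi and Weiner \cite{CW05} showed that the stress-energy tensor $T(f)$ is essentially self-adjoint for real $f$ with $\sum|n|^{3/2}|\hat f_n|<\infty$. Building on this, Carpi, Del Vecchio, Iovieno and Tanimoto \cite{CDIT21} extended every positive energy representation continuously to the group $\D^s(S^1)$ of Sobolev diffeomorphisms for $s>3$. To our knowledge this is the best continuous extension available for general $(c,h)$. They asked how far the regularity can be lowered, and whether the global multiplier representations with the Bott cocycle extend.

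More is known in special cases. Del Vecchio, Iovieno and Tanimoto \cite{DIT20} implemented piecewise smooth $C^1$-diffeomorphisms in any conformal net, and reached $s>2$ for integer $c$ and certain $h$ by working in Fock space. The Hilbert--Schmidt condition governing implementability in Fock space is in fact known to characterize the Weil--Petersson class $\WP$ of Teichm\"uller theory \cite{TT06,HS12,She18}; see \cite{FS25,BJ25} for related results on Gaussian fields. The unitary bosonic Fock realizations, however, only reach $c\ge1$, $h\ge(c-1)/24$, cf.\ \cite{Ner16}. Even together with their tensor products, they miss the discrete series and the vacuum representations with non-integer $c$.

In this paper we answer both questions of \cite{CDIT21}. Every positive energy representation extends continuously to $\WP$, and the multiplier representations extend to its universal cover (Theorems \ref{th:irr} and \ref{th:main}). The group $\WP$ contains $\D^s(S^1)$ for all $s>\frac32$ and the $C^{1,\alpha}$-diffeomorphisms for all $\alpha>\frac12$. One cannot go further by continuity: if $c>0$, the extension is a homeomorphism of $\WP$ onto the closure of the image of $\diff$ (Theorem \ref{th:closure}). Moreover, if smooth diffeomorphisms converge uniformly to a homeomorphism outside $\WP$, the unitaries representing them tend weakly to zero (Theorem \ref{th:weak}). We also obtain the optimal form of the theorem of \cite{CW05} (Theorem \ref{th:esa}).

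The method of \cite{CDIT21} is to transform $T$ by a non-smooth $\g$, which involves three derivatives of $\g$. Instead, we join a smooth $\g$ to the identity by a path along which $\log\g'$ varies linearly, and bound the speed of a finite energy vector by the $H^{3/2}$-norm of the velocity field. Behind this lies the classical fact that the invariant K\"ahler metrics associated with $\diff$ are $H^{3/2}$-metrics \cite{Kir87,NV90}. For the converse we use tensor products to compare an arbitrary representation with a Fock representation, where $\log\g'$ can be read off from the mean of a Gaussian distribution. The affine Fock realization and the multiplicative dependence on $(c,h)$ are both familiar from the work of Neretin, see \cite{Ner16}.

Section \ref{pre} collects the facts that we use. Section \ref{ext} contains the extension theorem and its optimality. Section \ref{stress} treats the stress-energy tensor and Section \ref{nets} conformal nets. An open problem is stated in Section \ref{outlook}, and the Appendix proves the required properties of $\WP$.

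\section{Preliminaries}\label{pre}
\subsection{\texorpdfstring{$\diff$}{Diff(S1)} and the Virasoro algebra}
\paragraph{Function spaces.}
We identify $S^1$ with $\RR/2\pi\ZZ$. For $f=\sum\hat f_ne^{in\theta}$ and $s>0$ put
\[
 [f]_s=\Big(\sum_n|n|^{2s}|\hat f_n|^2\Big)^{1/2},\qquad \|f\|_A=\sum_n|\hat f_n|.
\]
Thus $H^s=\{f\in L^2:[f]_s<\infty\}$ and $\|f\|_\infty\le\|f\|_A\le|\hat f_0|+2[f]_{3/2}$. We recall the Douglas formula
\begin{equation}\label{eq:douglas}
 4\pi^2[u]_{1/2}^2=\iint_{S^1\times S^1}\frac{|u(x)-u(y)|^2}{|e^{ix}-e^{iy}|^2}\,dx\,dy.
\end{equation}
The antisymmetric form $\int\f\,du$ extends continuously to $H^{1/2}\times H^{1/2}$, and for real $\f$
\begin{equation}\label{eq:dual}
 [\f]_{1/2}=\sup\Big\{\frac1{2\pi}\Big|\int\f\,du\Big|: u\in C^\infty(S^1,\RR),\ [u]_{1/2}=1\Big\}.
\end{equation}

\paragraph{The diffeomorphism group.}
The universal cover $\tdiff$ consists of the smooth diffeomorphisms of $\RR$ with $\g(\theta+2\pi)=\g(\theta)+2\pi$. We write $\iota$ for the identity, $R(a)$ for $\theta\mapsto\theta+a$, and $\Exp(tf)$ for the flow of $f\in C^\infty(S^1,\RR)$. Since $\diff$ is simple and rotations are exponentials, the exponentials generate $\tdiff$. In the angle variable, the Bott cocycle of \cite{FH05} is
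\begin{equation}\label{eq:bott}
 B(\g_1,\g_2)=-\frac1{48\pi}\left(\int_{S^1}\log(\g_1\g_2)'\,d\log\g_2'-\int_{S^1}(\g_1\g_2-\iota)(\g_2'-1)\,d\theta\right).
\end{equation}

\paragraph{The stress-energy tensor.}
Let $\HH^\fin(c,h)$ be the irreducible unitary module for the relations
\[
 [L_n,L_m]=(n-m)L_{n+m}+\tfrac c{12}(n^3-n)\delta_{n+m,0}
\]
generated by a unit vector $v$ with $L_0v=hv$ and $L_nv=0$ for $n>0$. Let $\HH(c,h)$ be its completion. Such a module exists for all $c\ge1$, $h\ge0$, and for a discrete set of pairs with $0\le c<1$, $h\ge0$. It is trivial exactly when $c=0$ \cite{KR87}. We have
\begin{equation}\label{eq:level}
 \|L_{-n}v\|^2=2nh+\tfrac c{12}(n^3-n),\qquad n>0.
\end{equation}
The stress-energy tensor is $T(f)=\sum\hat f_nL_n$.

\subsection{Projective and multiplier representations}\label{reps}
Hilbert spaces are separable. The unitary group $\U(\HH)$ carries the strong operator topology and $\U(\HH)/\TT$ the quotient topology; both are Polish groups. A projective representation is a continuous homomorphism into $\U(\HH)/\TT$. A \textbf{positive energy multiplier representation} with central charge $c$ is a continuous map $U:\tdiff\to\U(\HH)$ such that
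\begin{equation}\label{eq:mult}
 U(\g_1)U(\g_2)=e^{icB(\g_1,\g_2)}U(\g_1\g_2)
\end{equation}
and $U(R(t))=e^{itL_0}$ with $L_0\ge0$.

Part (1) below is from \cite{GW85} and \cite[Section 2]{TL99}. Parts (2) and (3) are from \cite[Propositions 5.1 and 3.1]{FH05}. We write $C^\infty(L_0)$ for the common domain of the powers of $L_0$.

\begin{proposition}\label{pr:known}
On $\HH(c,h)$ the following hold for $f\in C^\infty(S^1,\RR)$ and $\xi\in C^\infty(L_0)$.
\begin{enumerate}[(1)]
\item $T(f)$ is essentially self-adjoint on $\HH^\fin(c,h)$. The operators $T(f)$ and $e^{itT(f)}$ preserve $C^\infty(L_0)$, and $t\mapsto e^{itT(f)}\xi$ is differentiable in the graph norm of every power of $L_0$.
\item There is an irreducible positive energy multiplier representation $U=U_{(c,h)}$ with $U(\Exp(f))\in\TT e^{iT(f)}$. If $\delta_s$ is a smooth curve in $\tdiff$ with $\delta_0=\iota$ and $\partial_s\delta_s|_{s=0}=f$, then $\frac d{ds}U(\delta_s)\xi|_{s=0}=iT(f)\xi$.
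\item For $\g\in\tdiff$, $U(\g)$ preserves $C^\infty(L_0)$ and
\[
 U(\g)L_0U(\g)^*\xi=T(\g'\circ\g^{-1})\xi+\frac c{48\pi}\int_{S^1}\big((\g''/\g')^2-\g'^2+1\big)d\theta\;\xi.
\]
\end{enumerate}
\end{proposition}

The same statements, irreducibility aside, hold for direct sums with a common $c$. We use two decomposition theorems.
\begin{enumerate}[(D1)]
\item A positive energy projective representation of $\diff$ is the image in $\U(\HH)/\TT$ of a direct sum $\bigoplus_jU_{(c,h_j)}$ with $h_j-h_k\in\ZZ$ \cite[Section 3.2]{CDIT21}, \cite[Section 3.2]{CKLW18}.
\item A positive energy multiplier representation with central charge $c$ is a direct integral of representations $U_{(c,h)}$. Indeed, it defines a continuous positive energy representation of the Virasoro group. Such a representation is smooth \cite[Theorem 2.18]{Zel17}, and hence is a direct integral of irreducible lowest weight representations by the main theorem of \cite{NS15}.
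\end{enumerate}

\subsection{The Weil--Petersson group}
Let $\tWP$ be the set of increasing, locally absolutely continuous homeomorphisms of $\RR$ with $\g(\theta+2\pi)=\g(\theta)+2\pi$ and $\log\g'\in H^{1/2}$. We give it the metric
\[
 d(\g_1,\g_2)=|\g_1(0)-\g_2(0)|+[\log\g_1'-\log\g_2']_{1/2},
\]
and set $\WP=\tWP/R(2\pi\ZZ)$. By \cite[Theorem 1.1]{She18}, this is the usual Weil--Petersson class. Since $e^\f$ is integrable for real $\f\in H^{1/2}$, the formula
\begin{equation}\label{eq:chart}
 \g_{a,\f}(\theta)=a+2\pi\,\frac{\int_0^\theta e^\f}{\int_0^{2\pi}e^\f}
\end{equation}
identifies $\tWP$ isometrically with $\RR\times(H^{1/2}(S^1,\RR)/\RR)$. So $\tWP$ is complete, separable and contractible, and $\tdiff$ is dense in it.

The next lemma is essentially known \cite{TT06,She18}. We prove it in the Appendix in the form that we need.

\begin{lemma}\label{lm:wp}
The following hold.
\begin{enumerate}[(a)]
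\item If $\g_n\to\g$ in $\tWP$, then $\g_n\to\g$ uniformly and $\g_n'\to\g'$ in $L^1(S^1)$.
\item If $\g_n\in\tWP$ converge pointwise to $\g$ and $\sup_n[\log\g_n']_{1/2}<\infty$, then $\g\in\tWP$.
\item Each point of $\tWP$ has a neighborhood on which $[u\circ\g^{\pm1}]_{1/2}\le K[u]_{1/2}$ for all $u\in H^{1/2}$, with a fixed constant $K$.
\item $\tWP$ and $\WP$ are Polish topological groups.
\item If $\g\in\WP$ is the identity on an open interval $I$, and $J$ is an interval with $\overline J\subset I$, then $\g$ is a limit in $\WP$ of smooth diffeomorphisms which are the identity on $J$.
\end{enumerate}
\end{lemma}

By (a) and (d), formula \eqref{eq:bott} defines a continuous function $B$ on $\tWP\times\tWP$, with $B(\g,\iota)=0$.

For $s>\frac32$, let $\D^s(S^1)$ be the topological group of $C^1$-diffeomorphisms whose lifts satisfy $\g-\iota\in H^s$, see \cite[Section 2.3]{CDIT21}. By \eqref{eq:douglas}, $[\log\g']_{1/2}\le[\g']_{1/2}/\min\g'$. Hence $\D^s(S^1)\subset\WP$, and the inclusion is continuous at $\iota$, so everywhere. The same holds for the universal covers. For $\frac12<\alpha\le1$, the $C^{1,\alpha}$-diffeomorphisms embed continuously in $\D^s(S^1)$ whenever $\frac32<s<1+\alpha$.

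\section{Extension of the \texorpdfstring{$\diff$}{Diff(S1)} representations to Weil--Petersson homeomorphisms}\label{ext}

\subsection{Irreducible case}
We work on $\HH(c,h)$ with $U=U_{(c,h)}$. For $E\ge1$, let $P_E$ be the spectral projection of $L_0$ for $[0,E]$. The letter $C$ denotes constants which may depend on $c$, but not on $h$ or $E$.

We start with energy bounds. They come from the quantum energy inequality of \cite{FH05}, which serves a similar purpose in \cite{CTW22,HT25}.

\begin{lemma}\label{lm:bound}
For every complex trigonometric polynomial $g$,
\begin{align}
 \|P_ET(g)P_E\|&\le C\big(E\|g\|_A+\sqrt E\,[g]_1\big),\label{eq:b1}\\
 \|T(g)P_E\|&\le C\big(E\|g\|_A+\sqrt E\,[g]_1+[g]_{3/2}\big).\label{eq:b2}
\end{align}
\end{lemma}
\begin{proof}
For smooth $p>0$ we have, as quadratic forms on $\HH^\fin(c,h)$,
\begin{equation}\label{eq:qei}
 T(p)\ge-\frac c{48\pi}\int_{S^1}\frac{p'^2}p\,d\theta.
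\end{equation}
Indeed, by homogeneity we may assume $\int1/p=2\pi$. Then $p=\g'\circ\g^{-1}$, where $\g^{-1}(\theta)=\int_0^\theta1/p$. Now \eqref{eq:qei} follows from Proposition \ref{pr:known}(3), because $L_0\ge0$, $\int(\g''/\g')^2=\int p'^2/p$ and $\int\g'^2\ge2\pi$.

For \eqref{eq:b1} it suffices to consider real $g\ne0$. Put $a=2\|g\|_A+[g]_1/\sqrt E$. Then $a\pm g\ge a/2$, and \eqref{eq:qei} gives
\[
 aL_0\pm T(g)\ge-\frac c{12a}[g]_1^2\ge-\frac c{12}\sqrt E\,[g]_1.
\]
Compressing by $P_E$ proves \eqref{eq:b1}.

For \eqref{eq:b2}, split $g$ into the parts with frequencies $n>E$, $|n|\le E$ and $n<-E$. The first part annihilates the range of $P_E$. The second maps it into the range of $P_{2E}$, and is estimated by \eqref{eq:b1}. The third gives an operator $X=\sum_{m>E}b_mL_{-m}$, where $b_m=\hat g_{-m}$. Let $\xi=P_E\xi$ be a unit vector. Since $X^*\xi=0$, and $\<\xi,L_j\xi\>=0$ for $|j|>E$,
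\[
 \|X\xi\|^2=\<\xi,[X^*,X]\xi\>=\frac c{12}\sum_{n>E}(n^3-n)|b_n|^2+\<\xi,T(k)\xi\>,
\]
where $\hat k_j=\sum_{n-m=j}(n+m)\bar b_nb_m$ for $|j|\le E$, and $\hat k_j=0$ otherwise. For $n,m>E$ we have $n+m\le2E^{-2}(nm)^{3/2}$, so $|\hat k_j|\le2E^{-2}[g]_{3/2}^2$ by the Cauchy--Schwarz inequality. Therefore $\|k\|_A\le6E^{-1}[g]_{3/2}^2$ and $[k]_1\le3E^{-1/2}[g]_{3/2}^2$. Applying \eqref{eq:b1} to $k$, we obtain $\|X\xi\|^2\le C[g]_{3/2}^2$.
\end{proof}

It follows that the series $T(g)\xi$ converges for all $g\in H^{3/2}$ and $\xi\in\HH^\fin(c,h)$. The lemma remains valid for such $g$, and in particular
\begin{equation}\label{eq:b3}
 \|T(g)P_E\|\le CE\big(|\hat g_0|+[g]_{3/2}\big).
\end{equation}

\begin{proposition}\label{pr:lip}
There is an absolute constant $\varepsilon>0$ such that, for all $\g\in\tdiff$ with $d(\g,\iota)\le\varepsilon$,
\begin{equation}\label{eq:lip}
 \|(U(\g)-1)P_E\|\le CE\,d(\g,\iota).
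\end{equation}
\end{proposition}
\begin{proof}
Choose $\varepsilon$ and $K$ so that Lemma \ref{lm:wp}(c) holds on the closed $\varepsilon$-ball about $\iota$. Write $\g=\g_{a,\f}$ with $\f$ smooth, and put $\g_t=\g_{ta,t\f}$. For $0\le t\le1$ this is a smooth path from $\iota$ to $\g$ inside the ball. Let $f_t=(\partial_t\g_t)\circ\g_t^{-1}\in C^\infty(S^1,\RR)$. Then
\[
 f_t'\circ\g_t=\partial_t\log\g_t'=\f+\text{const},\qquad f_t(ta)=a.
\]
Hence $[f_t]_{3/2}=[\f\circ\g_t^{-1}]_{1/2}\le K[\f]_{1/2}$, and the mean of $f_t$ is at most $|a|+2[f_t]_{3/2}$ in modulus. By \eqref{eq:b3},
\begin{equation}\label{eq:speed}
 \|T(f_t)P_E\|\le CE\,d(\g,\iota),\qquad \|f_t\|_\infty\le C\,d(\g,\iota).
\end{equation}

Fix $t$ and let $\delta_s=\g_{t+s}\g_t^{-1}$, a curve with tangent $f_t$ at $s=0$. By \eqref{eq:mult},
\[
 U(\g_{t+s})^*=e^{icB(\delta_s,\g_t)}U(\g_t)^*U(\delta_s)^*.
\]
Up to constants, $\log\g_{t+s}'$ and $\log\g_t'$ are both multiples of $\f$. So the first integral in $B(\delta_s,\g_t)$ vanishes, and
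\[
 \beta_t:=\partial_sB(\delta_s,\g_t)|_{s=0}=\frac1{48\pi}\int_{S^1}(f_t\circ\g_t)(\g_t'-1)\,d\theta,\qquad|\beta_t|\le\tfrac1{12}\|f_t\|_\infty.
\]
Let $\xi=P_E\xi$. Since $U(\delta_s)^*\xi-\xi=-U(\delta_s)^*(U(\delta_s)\xi-\xi)$, Proposition \ref{pr:known}(2) yields
\[
 \frac d{dt}U(\g_t)^*\xi=-iU(\g_t)^*\big(T(f_t)-c\beta_t\big)\xi.
\]
Here $T(f_t)$ acts on the fixed vector $\xi$, so \eqref{eq:speed} applies. By the mean value inequality,
$\|U(\g)\xi-\xi\|=\|U(\g)^*\xi-\xi\|\le CE\,d(\g,\iota)\|\xi\|$.
\end{proof}

\begin{theorem}\label{th:irr}
$U_{(c,h)}$ extends uniquely to a continuous map $\tWP\to\U(\HH(c,h))$, and the extension satisfies \eqref{eq:mult}.
\end{theorem}
\begin{proof}
The ranges of the $P_E$ have dense union. Thus \eqref{eq:lip} shows that $U(\delta)\to1$ strongly when $\delta$ is smooth and $d(\delta,\iota)\to0$.

Let $\g_n\in\tdiff$ converge to $\g\in\tWP$, and put $\delta_{nm}=\g_n^{-1}\g_m$. As $n,m\to\infty$ we have $\delta_{nm}\to\iota$ by Lemma \ref{lm:wp}(d), and $B(\g_n,\delta_{nm})\to B(\g,\iota)=0$. Hence, for every $\xi$,
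\[
 \|U(\g_m)\xi-U(\g_n)\xi\|=\|e^{-icB(\g_n,\delta_{nm})}U(\delta_{nm})\xi-\xi\|\longrightarrow0.
\]
So $U(\g_n)$ converges strongly to an isometry $U(\g)$. Interlacing two sequences shows that the limit depends only on $\g$. Relation \eqref{eq:mult} passes to the limit. In particular $U(\g)U(\g^{-1})\in\TT1$, so $U(\g)$ is unitary.

Finally, let $\g_n\to\g$ in $\tWP$ and fix $\xi$. Choose smooth $\eta_n$ with $d(\eta_n,\g_n)<1/n$ and $\|U(\eta_n)\xi-U(\g_n)\xi\|<1/n$. Then $\eta_n\to\g$, hence $U(\g_n)\xi\to U(\g)\xi$. Uniqueness follows from density.
\end{proof}

\subsection{Direct integrals of irreducible representations}
Since we have kept track of the phases, and our constants do not depend on $h$, no fragmentation argument is needed in the reducible case.

\begin{theorem}\label{th:main}
\begin{enumerate}[(1)]
\item Every positive energy multiplier representation of $\tdiff$ extends uniquely to a continuous map $\tWP\to\U(\HH)$, and the extension satisfies \eqref{eq:mult}.
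\item Every positive energy projective representation of $\diff$ extends uniquely to a projective representation of $\WP$.
\end{enumerate}
\end{theorem}
\begin{proof}
In a direct sum or direct integral of representations $U_{(c,h)}$, the operators $U(\g)$ and $P_E$ act fibrewise, so \eqref{eq:lip} holds. The proof of Theorem \ref{th:irr} used only \eqref{eq:lip} and \eqref{eq:mult}. With (D2), this gives (1). For (2), apply the same argument to the direct sum in (D1). There $U(R(2\pi))$ is a scalar, so the resulting projective representation factors through $\WP$.
\end{proof}

\begin{corollary}\label{cr:sobolev}
Every positive energy projective representation of $\diff$ extends continuously to $\D^s(S^1)$ for $s>\frac32$, and to the $C^{1,\alpha}$-diffeomorphisms for $\alpha>\frac12$. Every positive energy multiplier representation extends continuously to the universal covers of these groups, with the Bott cocycle.
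\end{corollary}
\begin{proof}
Compose with the continuous inclusions into $\WP$ and $\tWP$.
\end{proof}

\subsection{Optimality}
For $\g\in\tWP$ put
\[
 m_{c,h}(\g)=|\<v,U_{(c,h)}(\g)v\>|.
\]
This is a continuous function with values in $[0,1]$, and $m_{c,h}(\g^{-1})=m_{c,h}(\g)$. We are going to bound $[\log\g']_{1/2}$ in terms of it.

\paragraph{Comparison of representations.}
Let $w$ be a unit lowest weight vector of weight $h$ in any unitary positive energy Virasoro module with central charge $c$. It generates a copy of $\HH(c,h)$ which reduces all the $e^{iT(f)}$. As the exponentials generate $\tdiff$, the integrated representation satisfies
\begin{equation}\label{eq:w}
 |\<w,U(\g)w\>|=m_{c,h}(\g),
\end{equation}
first for smooth $\g$, and then on $\tWP$ by continuity.

\begin{lemma}\label{lm:compare}
If $c>0$, there is $N$ such that $m_{c,h}^N\le m_{1,0}$. If $c>0$ and $h>0$, there is $N$ such that $m_{c,h}^N\le m_{13,1/2}$.
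\end{lemma}
\begin{proof}
Applying \eqref{eq:w} to a tensor product of lowest weight vectors gives $m_{c+c',h+h'}=m_{c,h}\,m_{c',h'}$. Let $(c_0,h_0)$ be $(1,0)$ or $(13,\frac12)$, respectively. Choose $N$ with $Nc-c_0\ge1$ and $Nh-h_0\ge0$. Then $(Nc-c_0,Nh-h_0)$ is a unitary pair, and $m_{c,h}^N=m_{c_0,h_0}\,m_{Nc-c_0,Nh-h_0}\le m_{c_0,h_0}$.
\end{proof}

\paragraph{Computations in Fock space.}
Consider the Fock representation of $[a_n,a_m]=n\delta_{n+m,0}$, with $a_n^*=a_{-n}$, $a_0=0$ and vacuum $\Omega$. For real smooth $u$, let $J(u)$ be the self-adjoint closure of $\sum\hat u_na_n$. The unitaries $e^{iJ(u)}$ act irreducibly, and the spectral distribution of $J(u)$ in $\Omega$ is the centered Gaussian of variance $\frac12[u]_{1/2}^2$. For $\kappa,q\in\RR$ the operators
\[
 L_n=\tfrac12\sum_k{:}a_{n-k}a_k{:}+(q+i\kappa n)a_n+\tfrac12(\kappa^2+q^2)\delta_{n,0}
\]
define a unitary Virasoro module with $c=1+12\kappa^2$, in which $\Omega$ is a lowest weight vector of weight $\frac12(\kappa^2+q^2)$ \cite[Section 3.4]{KR87}. Let $U^{\kappa,q}$ be the integrated representation. The following transformation law is standard, cf.\ \cite{BS90,Ner16}; we check it in our conventions.

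\begin{lemma}\label{lm:fock}
Let $\g\in\tdiff$ and $\lambda_\g=\kappa\log\g'+q(\g-\iota)$. Then
\begin{equation}\label{eq:current}
 U^{\kappa,q}(\g)J(u)U^{\kappa,q}(\g)^*=J(u\circ\g^{-1})-\frac1{2\pi}\int\lambda_\g\,du,
\end{equation}
and $U^{\kappa,q}(\g)\in\TT\,U^{0,0}(\g)e^{iJ(\lambda_\g)}$.
\end{lemma}
\begin{proof}
As $\lambda_{\g_1\g_2}=\lambda_{\g_1}\circ\g_2+\lambda_{\g_2}$, the elements satisfying \eqref{eq:current} for all $u$ form a subgroup. So it suffices to treat $\g_t=\Exp(tf)$. The space $C^\infty(L_0)$ is an invariant core for the $J(u)$, on which $\|J(u)\xi\|\le C[u]_1\|(1+L_0)\xi\|$. From $[L_n,a_m]=-ma_{n+m}+n(q+i\kappa n)\delta_{n+m,0}$ we get, on this space,
\[
 i[T(f),J(u)]=-J(fu')-\frac1{2\pi}\int(\kappa f'+qf)\,du.
\]
Let $u_t=u\circ\g_t^{-1}$, so that $\partial_tu_t=-fu_t'$. For $\xi,\eta\in C^\infty(L_0)$, Proposition \ref{pr:known}(1) allows us to differentiate:
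\[
 \frac d{dt}\<e^{itT(f)}\eta,J(u_t)e^{itT(f)}\xi\>=\frac{\<\eta,\xi\>}{2\pi}\int(\kappa f'+qf)\,du_t=\frac{\<\eta,\xi\>}{2\pi}\,\frac d{dt}\int\lambda_{\g_t}\,du.
\]
Integration gives \eqref{eq:current}. The last claim follows from irreducibility and the Weyl relation $e^{iJ(\lambda)}J(u)e^{-iJ(\lambda)}=J(u)-\frac1{2\pi}\int\lambda\,du$.
\end{proof}

\begin{proposition}\label{pr:gauss}
Let $\g\in\tdiff$.
\begin{enumerate}[(a)]
\item If $m=m_{13,1/2}(\g)>0$, then $[\log\g']_{1/2}^2\le8m^{-4}\log(1/m)$. This also holds for $\g\in\tWP$.
\item If $m=m_{1,0}(\g)>0$, then $[u\circ\g]_{1/2}\le2m^{-2}[u]_{1/2}$ for real smooth $u$.
\item $m_{1,q^2/2}(\g)\ge m_{1,0}(\g)-|q|\,[\g-\iota]_{1/2}$ for $q\in\RR$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\Psi=U^{\kappa,0}(\g)^*\Omega$ and $m=|\<\Omega,\Psi\>|>0$, and let $u$ be real and smooth with $[u]_{1/2}=1$. The distribution of $J(u)$ in $\Omega$ is Gaussian with mean $0$ and variance $\sigma^2=\frac12$. By \eqref{eq:current}, its distribution in $\Psi$ is Gaussian with mean and variance
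\[
 \mu=-\frac\kappa{2\pi}\int\log\g'\,du,\qquad\tau^2=\tfrac12[u\circ\g^{-1}]_{1/2}^2.
\]
Call the two densities $p_0$ and $p_1$. Applying the Cauchy--Schwarz inequality in each fibre of the spectral decomposition of $J(u)$, we get
\[
 m\le\int_\RR\sqrt{p_0p_1}=\Big(\frac{2\sigma\tau}{\sigma^2+\tau^2}\Big)^{1/2}\exp\Big(-\frac{\mu^2}{4(\sigma^2+\tau^2)}\Big).
\]
Both factors are at most $1$, so each is at least $m$. The first gives $\sigma^2+\tau^2\le4\sigma^2m^{-4}=2m^{-4}$. The second then gives $\mu^2\le8m^{-4}\log(1/m)$.

For (a), take $\kappa=1$ and use \eqref{eq:w} and \eqref{eq:dual}. The inequality extends to $\tWP$ by continuity. For (b), take $\kappa=0$, replace $\g$ by $\g^{-1}$, and use $\tau\le2\sigma m^{-2}$. Part (c) follows from the last claim of Lemma \ref{lm:fock} with $\kappa=0$, since $\|(e^{iJ(\lambda)}-1)\Omega\|\le\|J(\lambda)\Omega\|\le[\lambda]_{1/2}$.
\end{proof}

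\paragraph{The closure of the diffeomorphism group.}
We can now recover $\WP$, with its topology, from any non-trivial representation.

\begin{theorem}\label{th:closure}
Let $U$ be a positive energy projective representation of $\diff$ with $c>0$. Its extension is an isomorphism of topological groups from $\WP$ onto the closure of $U(\diff)$ in $\U(\HH)/\TT$.
\end{theorem}
\begin{proof}
Suppose that $U(\g_n)\to1$ in $\U(\HH)/\TT$, where $\g_n\in\tWP$. We claim that $\g_n$ tends to the identity in $\WP$. Choose representatives $u_n$ of $U(\g_n)$ with $u_n\to1$ strongly. Restricting to a summand in (D1), we may assume $\HH=\HH(c,h)$.

The space $\HH\otimes\HH$ contains a unit lowest weight vector $w$ of some weight $h_1>0$. If $h>0$, take $w=v\otimes v$. If $h=0$, normalize $L_{-2}v\otimes v-v\otimes L_{-2}v$. This vector is non-zero, and it is annihilated by $L_1$ and $L_2$ because $L_1L_{-2}v=3L_{-1}v=0$ and $L_2L_{-2}v=\frac c2v$. By \eqref{eq:w},
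\[
 m_{2c,h_1}(\g_n)=|\<w,(u_n\otimes u_n)w\>|\longrightarrow1.
\]
Lemma \ref{lm:compare} gives $m_{13,1/2}(\g_n)\to1$, and Proposition \ref{pr:gauss}(a) gives $[\log\g_n']_{1/2}\to0$.

Put $t_n=\g_n(0)$. Then $R(-t_n)\g_n\to\iota$ in $\tWP$, so $U(R(t_n))\to1$ projectively by Theorem \ref{th:main}. By \eqref{eq:level}, both $h+2$ and $h+3$ are eigenvalues of $L_0$. Hence $e^{it_n}\to1$, which proves the claim.

Thus $U$ is an isomorphism of topological groups from $\WP$ onto its image. A subgroup of a Polish group which is Polish in the relative topology is closed \cite[Section 9]{Kec95}. So the image is closed, and $U(\diff)$ is dense in it.
\end{proof}

\begin{corollary}\label{cr:sharp}
Let $U$ be as in Theorem \ref{th:closure}.
\begin{enumerate}[(1)]
\item Let $G$ be a topological group of homeomorphisms of $S^1$ in which $\diff$ is dense and convergence implies pointwise convergence. Then $U$ extends to a projective representation of $G$ if and only if $G\subset\WP$ with continuous inclusion.
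\item $U$ is continuous for the $H^s$-topology on $\diff$ if and only if $s>\frac32$. It is continuous for the $C^{1,\alpha}$-topology if and only if $\alpha>\frac12$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Sufficiency is Theorem \ref{th:main}. Conversely, an extension takes values in the closure of $U(\diff)$. By Theorem \ref{th:closure} it induces a continuous map $G\to\WP$ which is the identity on $\diff$. Taking pointwise limits shows that this map is the inclusion.

(2) Sufficiency is Corollary \ref{cr:sobolev}. By Theorem \ref{th:closure}, it remains to find smooth $\g_n$ tending to $\iota$ in $H^{3/2}$, respectively in $C^{1,1/2}$, with $[\log\g_n']_{1/2}\not\to0$.

Let $p_n=(\sum_{k=1}^nk^{-1})^{-1}\sum_{k=1}^nk^{-1}\cos k\theta$. Then $p_n$ has mean zero, $p_n(0)=1$, and $p_n\to0$ in $H^{1/2}$. Take a smooth $F:\RR\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[\frac12,\infty)$. By \eqref{eq:douglas}, $\psi_n=F\circ p_n\to0$ in $H^{1/2}$. Each $\psi_n$ equals $0$ on an interval and $1$ on another. So we can choose $0<r_n<1$ such that $\f_n=\log(1-r_n\psi_n)$ has $[\f_n]_{1/2}\ge1$. On the other hand, $\g_{0,\f_n}\to\iota$ in $H^{3/2}$.

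For the H\"older scale take $\f_n=n^{-1/2}\sum_{k=1}^n2^{-k/2}\cos2^k\theta$. The partial sums of the Weierstrass series are bounded in $C^{0,1/2}$, so $\g_{0,\f_n}\to\iota$ in $C^{1,1/2}$, whereas $[\f_n]_{1/2}^2=\frac12$.
\end{proof}

Weak limits do not lead beyond $\WP$ either.

\begin{theorem}\label{th:weak}
Let $U$ be a positive energy multiplier representation with $c>0$. If $\g_n\in\tdiff$ converge uniformly to a homeomorphism $\g\notin\tWP$, then $U(\g_n)\to0$ in the weak operator topology.
\end{theorem}
\begin{proof}
By (D2) and dominated convergence we may assume $U=U_{(c,h)}$. The vectors $U(\delta)v$, $\delta\in\tdiff$, are total, and
$|\<U(\delta_1)v,U(\g_n)U(\delta_2)v\>|=m_{c,h}(\delta_1^{-1}\g_n\delta_2)$.
The sequence $\delta_1^{-1}\g_n\delta_2$ satisfies the same hypotheses as $\g_n$, so it is enough to prove $m_{c,h}(\g_n)\to0$. Suppose instead that $\inf_nm_{c,h}(\g_n)>0$ along a subsequence.

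We first reduce to $h>0$. Lemma \ref{lm:compare} gives $\inf_nm_{1,0}(\g_n)>0$. Proposition \ref{pr:gauss}(b), applied to $\cos$ and $\sin$, shows that $[e^{i\g_n}]_{1/2}$ is bounded. By equicontinuity there is $r>0$ such that $|\g_n(x)-\g_n(y)|\le\frac\pi2|e^{i\g_n(x)}-e^{i\g_n(y)}|$ for $|x-y|\le r$ and all $n$. The functions $\g_n-\iota$ are also uniformly bounded, so $[\g_n-\iota]_{1/2}$ is bounded by \eqref{eq:douglas}. By Proposition \ref{pr:gauss}(c), $\inf_nm_{1,q^2/2}(\g_n)>0$ for some small $q>0$.

Now Lemma \ref{lm:compare} gives $\inf_nm_{13,1/2}(\g_n)>0$. By Proposition \ref{pr:gauss}(a), $[\log\g_n']_{1/2}$ is bounded. Then $\g\in\tWP$ by Lemma \ref{lm:wp}(b), a contradiction.
\end{proof}

\section{The stress-energy tensor on \texorpdfstring{$H^{3/2}$}{H(3/2)} vector fields}\label{stress}
Let $c>0$. By \eqref{eq:b3} and \eqref{eq:level}, the series $T(f)$ for a real $f$ converges on $\HH^\fin(c,h)$ if and only if $f\in H^{3/2}$. The next theorem therefore has the weakest possible hypothesis. As in \cite{CW05}, we commute $T(f)$ with a cutoff in $L_0$. Our bound on the commutator diverges, but slowly enough.

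\begin{theorem}\label{th:esa}
For every real $f\in H^{3/2}$, $T(f)$ is essentially self-adjoint on $\HH^\fin(c,h)$. If real $f_k$ converge to $f$ in $H^{3/2}$, then $\overline{T(f_k)}\to\overline{T(f)}$ in the strong resolvent sense.
\end{theorem}
\begin{proof}
Clearly $T(f)$ is symmetric. Fix a smooth $\chi:\RR\to[0,1]$, supported in $(-2,2)$ and equal to $1$ on $[0,1]$. Put $\chi_E=\chi(L_0/E)$ for $E\ge2$. For real $g\in H^{3/2}$ the operator $T(g)\chi_E$ is bounded, and we set $K_E(g)=(T(g)\chi_E)^*-T(g)\chi_E$. Suppose that $T(f)^*\xi=\pm i\xi$. Then
\begin{equation}\label{eq:def}
 |\<\xi,K_E(f)\xi\>|=2\<\xi,\chi_E\xi\>\longrightarrow2\|\xi\|^2\qquad(E\to\infty).
\end{equation}
Write $f=g+r$, where $g$ is the part with frequencies $|n|\le E/2$. We have $\|r\|_A\le CE^{-1}[r]_{3/2}$ and $[r]_1\le CE^{-1/2}[r]_{3/2}$. So \eqref{eq:b2} gives
\[
 \|K_E(r)\|\le2\|T(r)P_{2E}\|\le C[r]_{3/2}\longrightarrow0.
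\]

On finite energy vectors $K_E(g)=[\chi_E,T(g)]$, and $T(g)$ changes the energy by at most $E/2$. Hence $K_E(g)=Q_EK_E(g)Q_E$, where $Q_E$ is the spectral projection of $L_0$ for $[E/2,3E]$. With $g_s=g(\cdot-s)$ we have $[e^{isL_0},T(g)]=T(g_s-g)e^{isL_0}$, and
\[
 \|g_s-g\|_A\le|s|\sum_{|n|\le E/2}|n\hat f_n|\le C|s|\sqrt{\log E}\,[f]_{3/2},\qquad[g_s-g]_1\le|s|\sqrt E\,[f]_{3/2}.
\]
Write $\chi(x)=\int\psi(t)e^{itx}dt$ with $\psi$ a Schwartz function. By \eqref{eq:b1},
\[
 \|K_E(g)\|\le\int|\psi(t)|\,\|P_{3E}T(g_{t/E}-g)P_{3E}\|\,dt\le C\sqrt{\log E}\,[f]_{3/2}.
\]
Taking $E=2^j$ in \eqref{eq:def}, we obtain $2\|\xi\|^2\le C[f]_{3/2}\liminf_j\sqrt j\,\|Q_{2^j}\xi\|^2$. This lower limit is zero, because $\sum_j\|Q_{2^j}\xi\|^2\le3\|\xi\|^2$ while $\sum_jj^{-1/2}=\infty$. Thus $\xi=0$, and $T(f)$ is essentially self-adjoint.

By \eqref{eq:b3}, $T(f_k)\to T(f)$ pointwise on the common core $\HH^\fin(c,h)$. This implies strong resolvent convergence \cite[Theorem VIII.25(a)]{RS80}.
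\end{proof}

That flows of $H^{3/2}$ vector fields lie in $\WP$ was proved by Shen \cite{She18}. We recover this and identify their generators.

\begin{corollary}
The exponential map extends to a continuous map $\Exp:H^{3/2}(S^1,\RR)\to\WP$, and $U_{(c,h)}(\Exp(f))=e^{i\overline{T(f)}}$ up to a phase.
\end{corollary}
\begin{proof}
By Theorem \ref{th:esa}, $f\mapsto e^{i\overline{T(f)}}$ is strongly continuous on $H^{3/2}(S^1,\RR)$. Smooth functions are dense, so its values lie projectively in the closure of $U_{(c,h)}(\diff)$. Compose it with the inverse of the isomorphism of Theorem \ref{th:closure}. By density, the resulting map does not depend on $(c,h)$.
\end{proof}

\section{Conformal nets and Weil--Petersson covariance}\label{nets}
Let $(\A,U,\Omega)$ be a conformal net on $S^1$, as defined in \cite[Section 4]{CDIT21}. We use the following properties. The von Neumann algebras $\A(I)$, indexed by non-empty non-dense open intervals, increase with $I$. Each $\A(I)$ is generated by the $\A(J)$ with $\overline J\subset I$. Finally, $U$ is a positive energy projective representation of $\diff$ such that
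\begin{equation}\label{eq:cov}
 U(\g)\A(I)U(\g)^*=\A(\g I),\qquad U(\g)\in\A(I)'\ \text{ if }\g|_I=\mathrm{id}.
\end{equation}

\begin{proposition}\label{pr:net}
The extension of $U$ satisfies \eqref{eq:cov} for all $\g\in\WP$.
\end{proposition}
\begin{proof}
Let $\overline J\subset I$ and $x\in\A(J)$, and take smooth $\g_n\to\g$ in $\WP$. By uniform convergence, $\g_nJ\subset\g I$ for large $n$. Hence the strong limit $U(\g)xU(\g)^*$ of $U(\g_n)xU(\g_n)^*$ belongs to $\A(\g I)$. Varying $J$ gives one inclusion, and $\g^{-1}$ gives the other. If $\g|_I=\mathrm{id}$, choose the $\g_n$ as in Lemma \ref{lm:wp}(e). Then $U(\g)$ commutes with each $\A(J)$, hence with $\A(I)$.
\end{proof}

\subsection*{Representations of conformal nets}
Let $\rho=\{\rho_I\}$ be a locally normal representation of $\A$. There is a continuous multiplier representation $U^\rho$ of $\tdiff$, with the same cocycle as in the vacuum sector, such that
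\begin{equation}\label{eq:covrho}
 U^\rho(\g)\rho_I(x)U^\rho(\g)^*=\rho_{\g I}\big(U(\g)xU(\g)^*\big),\qquad x\in\A(I),
\end{equation}
see \cite{DFK04,Hen19} and \cite[Section 2]{Gui21}. It has positive energy by \cite{Wei06}. In contrast with \cite{CDIT21}, we need no assumption on the spectrum of $e^{2\pi iL_0^\rho}$.

\begin{proposition}
For every locally normal $\rho$, $U^\rho$ extends continuously to $\tWP$, and the extension satisfies \eqref{eq:covrho}.
\end{proposition}
\begin{proof}
The extension exists by Theorem \ref{th:main}(1). Let $x\in\A(J)$ with $\overline J\subset I$, and take smooth $\g_n\to\g$ in $\tWP$. For large $n$,
\[
 U^\rho(\g_n)\rho_I(x)U^\rho(\g_n)^*=\rho_{\g I}\big(U(\g_n)xU(\g_n)^*\big).
\]
Since $\rho_{\g I}$ is normal, we can pass to the limit. By Proposition \ref{pr:net}, both sides of \eqref{eq:covrho} are normal representations of $\A(I)$. They agree on every $\A(J)$, so they coincide.
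\end{proof}

\section{Outlook}\label{outlook}
Theorems \ref{th:closure} and \ref{th:weak} determine the homeomorphisms which can be represented by limits of operators representing smooth diffeomorphisms. They leave open a different question. Suppose that $\A$ is a non-trivial conformal net, and that a unitary $V$ satisfies $V\A(I)V^*=\A(\g I)$ for all $I$, with no approximation property assumed. Must $\g$ belong to $\WP$? Proposition \ref{pr:net} gives the converse, and a jump in the derivative of a piecewise smooth $\g$ is known to obstruct implementability \cite{DIT20}.

\appendix
\section{Appendix: The topology of the Weil--Petersson group}
We prove Lemma \ref{lm:wp}.

\paragraph{Exponential integrability.}
The Lebedev--Milin inequality, see e.g.\ \cite{OPS88}, states that $\log\frac1{2\pi}\int e^\f\le\hat\f_0+\frac12[\f]_{1/2}^2$ for real $\f\in H^{1/2}$. Suppose that real $\f_n$ are bounded in $H^{1/2}$ and converge to $\f$ in $L^2$. Then $\f\in H^{1/2}$, and
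\begin{equation}\label{eq:exp}
 e^{\pm\f_n}\text{ are bounded in }L^2,\qquad e^{\f_n}\to e^\f\text{ in }L^1.
\end{equation}
The second statement follows from the first and $|e^{\f_n}-e^\f|\le|\f_n-\f|(e^{\f_n}+e^\f)$.

Write $\g_n=\g_{a_n,\f_n}$ with $\f_n$ of mean zero. Then (a) follows from \eqref{eq:chart} and \eqref{eq:exp}. In (b), $a_n\to\g(0)$, and a subsequence of $\f_n$ converges in $L^2$ to some $\f\in H^{1/2}$. By \eqref{eq:exp}, $\g=\g_{\g(0),\f}$.

\paragraph{Composition operators.}
For an interval $I$ of length at most $2\pi$, let $\psi_I$ be the mean of $\psi$ on $I$. By \eqref{eq:douglas}, $|I|^{-1}\int_I|\psi-\psi_I|^2\le4\pi^2[\psi]_{1/2}^2$. The John--Nirenberg inequality \cite{JN61} thus provides $\varepsilon_0,M_0>0$ such that $|I|^{-1}\int_Ie^{|\psi-\psi_I|}\le M_0$ for all such $I$, whenever $[\psi]_{1/2}<\varepsilon_0$.

Given $\f_0$, choose a real trigonometric polynomial $p$ with $[\f_0-p]_{1/2}<\varepsilon_0$. For all $\f$ with $[\f-p]_{1/2}<\varepsilon_0$,
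\[
 \frac1{|I|}\int_Ie^{|\f-\f_I|}\le M:=M_0e^{2\|p\|_\infty}.
\]
If $I_1$ is either half of $I$, this and the Cauchy--Schwarz inequality give $|I|/(4M)\le\int_{I_1}e^{\f-\f_I}\le M|I|$. So $\g=\g_{a,\f}$ maps the two halves to intervals whose lengths have ratio at most $4M^2$. That is, $\g$ is $4M^2$-quasisymmetric.

By \cite{BA56}, $\g$ extends to a quasiconformal map of the disc with dilatation bounded in terms of $M$. Now $[u]_{1/2}^2$ is a fixed multiple of the least Dirichlet energy of an extension of $u$ to the disc, and this energy is quasi-invariant under quasiconformal maps. This proves (c) for smooth $u$, as in \cite{NSu95}. Both $\g$ and $\g^{-1}$ preserve null sets, because $\g'>0$ almost everywhere. So the general case follows by approximation, using \eqref{eq:douglas} and Fatou's lemma.

\paragraph{The group operations.}
Products and inverses of elements of $\tWP$ are locally absolutely continuous, and
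\[
 \log(\g_1\g_2)'=(\log\g_1')\circ\g_2+\log\g_2',\qquad\log(\g^{-1})'=-(\log\g')\circ\g^{-1}.
\]
By (c), $\tWP$ is a group. By (a), $\g_1\g_2(0)$ and $\g^{-1}(0)$ depend continuously on the elements. For (d) it remains to show that
\[
 [u_n\circ\g_n^{\pm1}-u\circ\g^{\pm1}]_{1/2}\to0\quad\text{whenever }\g_n\to\g\text{ and }[u_n-u]_{1/2}\to0.
\]
By (c) we may assume that $u_n=u$ is a trigonometric polynomial. Then $w_n=u\circ\g_n^{\pm1}-u\circ\g^{\pm1}$ tends to $0$ uniformly. By \eqref{eq:exp}, the integrals $\int\g_n'^2$ and $\int((\g_n^{-1})')^2=\int1/\g_n'$ are bounded, so $[w_n]_1$ is bounded. Hence $[w_n]_{1/2}^2\le\|w_n\|_\infty[w_n]_1\to0$. Thus $\tWP$ is a Polish group, and so is its quotient by the discrete central subgroup $R(2\pi\ZZ)$.

\paragraph{Local approximation.}
For (e), lift $\g$ so that it fixes $I$ pointwise. Then $\f=\log\g'$ vanishes on $I$. Fix $x_0\in J$ and a smooth $b\ge0$ with compact support in $I\setminus\overline J$ and $\int b=1$. Let $\f_n\to\f$ in $H^{1/2}$ be mollifications with shrinking kernels. For large $n$ they vanish on $J$ and on the support of $b$. By \eqref{eq:exp}, $t_n=2\pi-\int e^{\f_n}\to0$. For large $n$,
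\[
 \g_n(\theta)=x_0+\int_{x_0}^\theta(e^{\f_n}+t_nb)
\]
belongs to $\tdiff$ and is the identity on $J$. Finally, $\g_n(0)\to\g(0)$ and $\log\g_n'=\f_n+\log(1+t_nb)\to\f$ in $H^{1/2}$. \qed

{\small
\begin{thebibliography}{CKLW18}
\bibitem[BJ25]{BJ25} G. Baverez and A. Jego, Conformal welding and the matter--Liouville--ghost factorisation, arXiv:2502.17076.
\bibitem[BA56]{BA56} A. Beurling and L. Ahlfors, The boundary correspondence under quasiconformal mappings, \emph{Acta Math.} 96 (1956).
\bibitem[BS90]{BS90} D. Buchholz and H. Schulz-Mirbach, Haag duality in conformal quantum field theory, \emph{Rev. Math. Phys.} 2 (1990).
\bibitem[CDIT21]{CDIT21} S. Carpi, S. Del Vecchio, S. Iovieno and Y. Tanimoto, Positive energy representations of Sobolev diffeomorphism groups of the circle, \emph{Anal. Math. Phys.} 11 (2021), arXiv:1808.02384.
\bibitem[CKLW18]{CKLW18} S. Carpi, Y. Kawahigashi, R. Longo and M. Weiner, From vertex operator algebras to conformal nets and back, \emph{Mem. Amer. Math. Soc.} 254 (2018).
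\bibitem[CTW22]{CTW22} S. Carpi, Y. Tanimoto and M. Weiner, Local energy bounds and strong locality in chiral CFT, \emph{Comm. Math. Phys.} 390 (2022).
\bibitem[CW05]{CW05} S. Carpi and M. Weiner, On the uniqueness of diffeomorphism symmetry in conformal field theory, \emph{Comm. Math. Phys.} 258 (2005).
\bibitem[DFK04]{DFK04} C. D'Antoni, K. Fredenhagen and S. K\"oster, Implementation of conformal covariance by diffeomorphism symmetry, \emph{Lett. Math. Phys.} 67 (2004).
\bibitem[DIT20]{DIT20} S. Del Vecchio, S. Iovieno and Y. Tanimoto, Solitons and nonsmooth diffeomorphisms in conformal nets, \emph{Comm. Math. Phys.} 375 (2020).
\bibitem[FS25]{FS25} S. Fan and J. Sung, Quasi-invariance for SLE welding measures, arXiv:2502.15669.
\bibitem[FH05]{FH05} C. J. Fewster and S. Hollands, Quantum energy inequalities in two-dimensional conformal field theory, \emph{Rev. Math. Phys.} 17 (2005).
\bibitem[GW85]{GW85} R. Goodman and N. R. Wallach, Projective unitary positive-energy representations of ${\rm Diff}(S^1)$, \emph{J. Funct. Anal.} 63 (1985).
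\bibitem[Gui21]{Gui21} B. Gui, Categorical extensions of conformal nets, \emph{Comm. Math. Phys.} 383 (2021).
\bibitem[Hen19]{Hen19} A. Henriques, Loop groups and diffeomorphism groups of the circle as colimits, \emph{Comm. Math. Phys.} 366 (2019).
\bibitem[HT25]{HT25} A. Henriques and J. E. Tener, Integrating positive energy representations of the Virasoro algebra, arXiv:2506.08684.
\bibitem[HS12]{HS12} Y. Hu and Y. Shen, On quasisymmetric homeomorphisms, \emph{Israel J. Math.} 191 (2012).
\bibitem[JN61]{JN61} F. John and L. Nirenberg, On functions of bounded mean oscillation, \emph{Comm. Pure Appl. Math.} 14 (1961).
\bibitem[KR87]{KR87} V. G. Kac and A. K. Raina, \emph{Bombay lectures on highest weight representations of infinite dimensional Lie algebras}, World Scientific, 1987.
\bibitem[Kec95]{Kec95} A. S. Kechris, \emph{Classical descriptive set theory}, Springer, 1995.
\bibitem[Kir87]{Kir87} A. A. Kirillov, K\"ahler structure on the $K$-orbits of a group of diffeomorphisms of the circle, \emph{Funct. Anal. Appl.} 21 (1987).
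\bibitem[NSu95]{NSu95} S. Nag and D. Sullivan, Teichm\"uller theory and the universal period mapping via quantum calculus and the $H^{1/2}$ space on the circle, \emph{Osaka J. Math.} 32 (1995).
\bibitem[NV90]{NV90} S. Nag and A. Verjovsky, ${\rm Diff}(S^1)$ and the Teichm\"uller spaces, \emph{Comm. Math. Phys.} 130 (1990).
\bibitem[NS15]{NS15} K.-H. Neeb and H. Salmasian, Classification of positive energy representations of the Virasoro group, \emph{Int. Math. Res. Not.} (2015), arXiv:1402.6572.
\bibitem[Ner16]{Ner16} Yu. A. Neretin, The group of diffeomorphisms of the circle: reproducing kernels and analogs of spherical functions, arXiv:1601.02148.
\bibitem[OPS88]{OPS88} B. Osgood, R. Phillips and P. Sarnak, Extremals of determinants of Laplacians, \emph{J. Funct. Anal.} 80 (1988).
\bibitem[RS80]{RS80} M. Reed and B. Simon, \emph{Methods of modern mathematical physics I}, Academic Press, 1980.
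\bibitem[She18]{She18} Y. Shen, Weil--Petersson Teichm\"uller space, \emph{Amer. J. Math.} 140 (2018), arXiv:1304.3197.
\bibitem[TT06]{TT06} L. A. Takhtajan and L.-P. Teo, Weil--Petersson metric on the universal Teichm\"uller space, \emph{Mem. Amer. Math. Soc.} 183 (2006).
\bibitem[TL99]{TL99} V. Toledano Laredo, Integrating unitary representations of infinite-dimensional Lie groups, \emph{J. Funct. Anal.} 161 (1999).
\bibitem[Wei06]{Wei06} M. Weiner, Conformal covariance and positivity of energy in charged sectors, \emph{Comm. Math. Phys.} 265 (2006).
\bibitem[Zel17]{Zel17} C. Zellner, On the existence of regular vectors, in \emph{Representation theory -- current trends and perspectives}, EMS, 2017, arXiv:1510.08727.
\end{thebibliography}
}
\end{document}
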